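\documentclass[a4paper,twoside,notitlepage]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\MC}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\Dom}{\mathfrak{D}}
\newcommand{\ou}{\overline{u}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\TV}{Tot.Var.}
\DeclareMathOperator{\dist}{dist}
\newcounter{stepnb}
\newcommand{\firststep}{\setcounter{stepnb}{0}}
\newcommand{\step}[1]{\stepcounter{stepnb}\par\smallskip\noindent\textsc{Step \arabic{stepnb}:} #1.}

\begin{document}

\title{On the Optimal Sup-Norm Decay of Integrable BV Solutions\\
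to General Strictly Hyperbolic Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
The paper determines how fast the amplitude of a solution to a strictly hyperbolic $N\times N$ system decays, when the initial datum $\ou$ is integrable and has small total variation. If the characteristic speeds are nonlinear of order at most $p$ at the background state, the amplitude at time $t$ is bounded by $C(\norm{\ou}_{L^1}/t)^{1/(p+1)}$. The exponent is optimal for every system whose largest order is $p$. For genuinely nonlinear systems this replaces the logarithmic rate of Temple~\cite{Temple} and Young~\cite{Young} by $t^{-1/2}$. One linearly degenerate field is allowed, and the estimate then holds for the distance from its contact curve. In particular, pressure and velocity decay like $t^{-1/2}$ for the full Euler equations. We also characterize the systems for which the $L^1$ norm controls the decay, and we extend Young's sup-norm stability theorem to all strictly hyperbolic systems.
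\end{abstract}

\medskip
2020 \textit{Mathematics Subject Classification:} 35L65, 35L45, 35B40

\tableofcontents

\section{Introduction}

We are concerned with the initial value problem
\begin{align}
\label{eq:sys}
&u_t+A(u)u_x=0\,,\\
\label{eq:datum}
&u(0,x)=\ou(x)\,,
\end{align}
for an unknown $u(t,x)\in\R^N$, $t\geq0$, $x\in\R$, which stays close to a constant state. We take this state to be the origin. Near the origin the matrix $A(u)$ is smooth and has real, simple eigenvalues $\lambda_1(u)<\dots<\lambda_N(u)$. We fix unit right eigenvectors $r_i(u)$ and the dual basis $l_i(u)$ of left eigenvectors. Systems of conservation laws correspond to $A=DF$, but conservation form will not be needed.

For data with small total variation, Bianchini and Bressan~\cite{BB} proved that the solutions $S^\eps_t\ou$ of
\begin{equation}
\label{eq:visc}
u_t+A(u)u_x=\eps u_{xx}\,,\qquad u(0,\cdot)=\ou\,,
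\end{equation}
exist globally and converge in $L^1_{loc}$, as $\eps\to0+$, to a limit $S_t\ou=S^0_t\ou$. This limit is what we call the solution of \eqref{eq:sys}--\eqref{eq:datum}. For conservation laws with genuinely nonlinear or linearly degenerate fields, it is the entropy solution given by the Glimm scheme or by front tracking. Our data belong to
\[
\Dom(\overline\delta)\doteq\big\{\ou\in L^1(\R;\R^N)\ :\ \TV\ou\leq\overline\delta\,\big\}\,.
\]

Let $R_i$ be the integral curve of $r_i$ through the origin, and let $\mu_i$ be the characteristic speed along it:
\[
R_i'(s)=r_i(R_i(s))\,,\qquad R_i(0)=0\,,\qquad \mu_i(s)\doteq\lambda_i(R_i(s))\,.
\]
The \emph{order} $p_i$ of the $i$-th field is the least integer $q\geq1$ with $\mu_i^{(q)}(0)\neq0$, and $p_i=\infty$ if there is none. Genuine nonlinearity means $p_i=1$, while a simple inflection gives $p_i=2$. Since contact waves do not decay, we measure the amplitude by
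\[
d(u)\doteq\dist(u,\MC)\,,
\]
where the set $\MC$ and a nonempty set of indices $I$ are chosen in one of the following two ways.
\begin{description}
\item[(M0)] $\MC=\{0\}$ and $I=\{1,\dots,N\}$. Then $d(u)=|u|$.
\item[(M1)] For some index $k$ the function $\mu_k$ is constant on an interval $[-s_0,s_0]$. With $s_0>0$ small, we take $\MC=R_k([-s_0,s_0])$ and $I=\{1,\dots,N\}\setminus\{k\}$.
\end{description}
The first choice is available for every system.

The problem of finding a rate of decay that depends on the datum only through its $L^1$ norm goes back to Temple~\cite{Temple}. Its solution is our main result.

\begin{theorem}[Decay estimate]
\label{Th:decay}
Assume (M0) or (M1), and suppose that $p\doteq\max_{i\in I}p_i$ is finite. Then there exist $\overline\delta,C>0$ such that, for all $\ou\in\Dom(\overline\delta)$, $t>0$ and $\eps\geq0$,
\begin{equation}
\label{eq:decay}
\big\lVert d(S^\eps_t\ou)\big\rVert_{L^\infty}\leq
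C\left(\frac{\norm{\ou}_{L^1}}{t}\right)^{\frac1{p+1}}+C\left(\frac{\eps}{t}\right)^{\frac12}.
\end{equation}
\end{theorem}

Optimality and two further results are stated in \S~\ref{Ss:statements}. The proof does not show, or use, any decay of the total variation. It combines two facts about the viscous solution.
\begin{enumerate}
\item Along a characteristic of the $i$-th family, the amplitude of the $i$-th wave can grow only by a small fraction of the overall amplitude.
\item A suitable primitive of the solution, whose size is controlled by $\norm{\ou}_{L^1}$, increases at a definite rate along this characteristic as long as the $i$-th wave is large.
\end{enumerate}
The second fact is the mechanism behind Lax's estimate for a scalar law~\cite{Lax}. In both of them, the effect of the other families is absorbed by potentials of approaching waves, in the spirit of~\cite{Glimm,BB}. A scalar maximum principle then bounds the time needed to halve the amplitude.

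\subsection{Earlier results on decay}
\label{Ss:earlier}

We list the works that are closest to ours. A wider account can be found in~\cite{Daf}.
\begin{itemize}
\item
In~\cite{Lax} the bound $C(\norm{\ou}_{L^1}/t)^{1/2}$ is proved for a scalar law with uniformly convex flux. For the slower rates of degenerate scalar fluxes see~\cite{LiuPierre,Daf85}.
\item
In~\cite{GL,DiPerna} for two equations, and in~\cite{Liu1,Liu2} for $N$ equations, genuinely nonlinear waves are shown to decay like $t^{-1/2}$. Systems with an inflection are studied in~\cite{Zumbrun}. These rates concern data with \emph{compact support}, and the constants depend on the support.
\item
In~\cite{Temple} the first rate independent of the support is obtained, for two genuinely nonlinear conservation laws. It is a negative power of $\log(t/\norm{\ou}_{L^1})$.
\item
In~\cite{Young} the stability estimate $\norm{u(t)}_{L^\infty}\leq C\norm{\ou}_{L^\infty}$ is proved for Glimm solutions of $N\times N$ systems under the assumptions of Lax. As a consequence, Temple's decay theorem is extended to $N$ equations.
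\item
In~\cite[Chapter~XII]{Daf} the rate $t^{-1/2}$ is obtained for integrable data in the case of \emph{two} genuinely nonlinear conservation laws, by means of Riemann invariants. A recent decay estimate for bounded solutions, again for two equations, is in~\cite{Talamini}.
\item
In~\cite{BC,BY} Oleinik's inequality is extended to genuinely nonlinear fields of $N\times N$ systems. The estimate contains an additive term, the amount of interaction, for which no rate in terms of $\norm{\ou}_{L^1}$ is provided.
\end{itemize}
To our knowledge, no algebraic rate in terms of $\norm{\ou}_{L^1}$ was available for general systems with $N\geq3$, even genuinely nonlinear ones, or for general systems with a field of finite order $p_i\geq2$.

\subsection{Two models from continuum physics}

The first model is the Euler system in Lagrangian coordinates,
\[
V_t-U_x=0\,,\qquad U_t+P_x=0\,,\qquad \big(e+\tfrac12U^2\big)_t+(PU)_x=0\,.
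\]
The pressure $P$ is a smooth function of the specific volume $V$ and of the entropy, with $P_V<0$, and the temperature is positive. Fix a background state with pressure $P^*$ and velocity $U^*$. The middle speed is zero, and the contact curve is $\{P=P^*,\ U=U^*\}$. Thus (M1) applies, and $d$ is comparable to $|P-P^*|+|U-U^*|$. The acoustic speeds are $\pm\sqrt{-P_V}$, and the entropy is constant along the corresponding integral curves. If $P_{VV}\neq0$ at the background state, as for a polytropic gas, Theorem~\ref{Th:decay} gives
\[
\norm{P(t)-P^*}_{L^\infty}+\norm{U(t)-U^*}_{L^\infty}\leq C\sqrt{\norm{\ou}_{L^1}/t}\,,
\]
where $\ou$ is the initial perturbation. The entropy itself need not decay.

The second model is nonlinear elasticity,
\[
V_t-U_x=0\,,\qquad U_t-\sigma(V)_x=0\,,\qquad \sigma'>0\,.
\]
An odd stress $\sigma$ has an inflection at the natural state $V=0$. If $\sigma'''(0)\neq0$, both fields have order two there, and the amplitude is bounded by $C(\norm{\ou}_{L^1}/t)^{1/3}$.

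\subsection{Statements on optimality and on stability}
\label{Ss:statements}

By the scale invariance of~\eqref{eq:sys}, the best decay estimate in terms of the $L^1$ norm is described by one function of one variable.

\begin{definition}
The \emph{decay function} of the system is
\[
\Omega(r)\doteq\sup\Big\{\norm{d(S_t\ou)}_{L^\infty}\ :\ t>0\,,\ \ou\in\Dom(\overline\delta)\,,\ \norm{\ou}_{L^1}\leq rt\Big\}\,,\qquad r>0\,.
\]
\end{definition}

\begin{theorem}[Size of the decay function]
\label{Th:sharp}
Assume (M0) or (M1), let $p=\max_{i\in I}p_i$, and let $\overline\delta>0$ be small enough.
\begin{enumerate}
\item One has $\Omega(r)\to0$ as $r\to0+$ if and only if none of the functions $\mu_i$, $i\in I$, is constant on a nontrivial interval having $0$ as an endpoint.
\item If $p<\infty$, there are $c,C>0$ such that $c\,r^{1/(p+1)}\leq\Omega(r)\leq C\,r^{1/(p+1)}$ for all small $r$.
\item If $p=\infty$, there is no $\alpha>0$ such that $\Omega(r)=O(r^\alpha)$ as $r\to0+$.
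\end{enumerate}
\end{theorem}

The last statement requires no nonlinearity at all. With the choice (M0), it removes from the theorem of~\cite{Young} both the conservation form and the assumptions on the characteristic fields.

\begin{theorem}[Sup-norm stability]
\label{Th:stab}
Assume (M0) or (M1). Then there exist $\overline\delta,C>0$ such that
\[
\norm{d(S_t\ou)}_{L^\infty}\leq C\,\norm{d(\ou)}_{L^\infty}\qquad\text{for all }\ou\in\Dom(\overline\delta)\,,\ t\geq0\,.
\]
\end{theorem}

\begin{remark}
With two contact fields, the genuinely nonlinear waves need not decay uniformly. Take
\[
u_{1,t}-u_{1,x}=0\,,\qquad u_{2,t}+\big(\tfrac12u_2^2+u_1u_3\big)_x=0\,,\qquad u_{3,t}+u_{3,x}=0\,,
\]
with $\ou_1=h\mathbf 1_{[T,T+\ell]}$, $\ou_2=0$, $\ou_3=h\mathbf 1_{[-T-\ell,-T]}$ and $h>0$ small. The two pulses meet at the point $(T,0)$. By the Rankine--Hugoniot conditions, the Riemann problem there produces a rarefaction of the second family of strength $2h^2+O(h^4)$. The time $T$ is arbitrary, and $\norm{\ou}_{L^1}=2h\ell$ is as small as we like.
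\end{remark}

\section{Viscous approximations}
\label{S:viscous}

This section collects the tools used in the proofs. The rescaling $(t,x)\mapsto(t/\eps,x/\eps)$ turns~\eqref{eq:visc} into
\begin{equation}
\label{eq:par}
u_t+A(u)u_x=u_{xx}\,.
\end{equation}
It preserves the total variation of the datum and divides its $L^1$ norm by $\eps$. From now on, unless otherwise stated, $u$ is a solution of~\eqref{eq:par} and
\[
m\doteq\norm{u(0)}_{L^1}\,.
\]
We write $X\lesssim Y$ or $X=O(Y)$ for bounds whose constants depend only on $A$ and $\MC$. In particular, these constants do not depend on $m$, on the time interval, or on the small parameter $\delta$ introduced below. We will reduce $\delta$ finitely many times.

\subsection{Decomposition of the gradient}

The following statement is taken from~\cite{BB}. Part~(a) is Theorem~1 and Corollary~2.2 there. The decomposition in part~(b) is constructed in Sections~4 and~5, and the bound on its sources is the outcome of Section~10.

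\begin{proposition}[\cite{BB}]
\label{P:BB}
There are constants $K,L$ with the following property. For every sufficiently small $\delta>0$ there is a time $\hat t\lesssim\delta^{-2}$ such that, if $u(0)\in\Dom(\delta/K)$, then $u$ is global, smooth for $t>0$, and the following holds.
\begin{enumerate}
\item[(a)] One has $\norm{u(t)}_{L^\infty}\leq\TV u(t)\leq\delta$ for all $t\geq0$. The flow is $L$-Lipschitz in $L^1$ with respect to the datum, so that $\norm{u(t)}_{L^1}\leq Lm$. For $t\geq\hat t$ one has $|u_x|+|u_{xx}|\lesssim\delta^2$.
\item[(b)] For $t\geq\hat t$ there are scalar functions $v_j$ of class $C^{1,1}_{loc}$, unit vectors $\tilde r_j$ and locally Lipschitz speeds $\tilde\lambda_j$ such that
\begin{gather}
\label{eq:dec}
u_x=\sum_{j=1}^Nv_j\tilde r_j\,,\qquad
|\tilde r_j-r_j(u)|+|\tilde\lambda_j-\lambda_j(u)|\lesssim|v_j|\lesssim\delta^2\,,\\
\label{eq:vj}
v_{j,t}+(\tilde\lambda_jv_j)_x-v_{j,xx}=\phi_j\,,\qquad
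\int_{\hat t}^\infty\!\!\int_\R|\phi_j|\,dx\,dt\lesssim\delta\,.
\end{gather}
\end{enumerate}
\end{proposition}

We always assume $u(0)\in\Dom(\delta/K)$, and we take $\delta$ so small that $|u_x|\leq\delta$ for $t\geq\hat t$. The vectors $\tilde r_j$ are close to the basis $r_j(0)$. Hence, denoting by $q_j\doteq l_j(u)\cdot u_x$ the ordinary components of the gradient, \eqref{eq:dec} gives
\begin{equation}
\label{eq:qv}
|v_j|\lesssim|u_x|\,,\qquad |q_j-v_j|\lesssim|u_x|^2\,.
\end{equation}

\subsection{Transversal estimates}

Let $3\gamma$ be the smallest gap between the eigenvalues of $A(0)$, with $\gamma=1$ if $N=1$. For $\delta$ small, $\lambda_j(u)$ and $\tilde\lambda_j$ differ from $\lambda_j(0)$ by at most $\gamma$. We work on strips
\[
\Sigma=[t_0,t_1]\times\R\,,\qquad \hat t\leq t_0<t_1<\infty\,,
\]
and the role of the derivative along the $i$-th characteristics is played by the scalar operator
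\[
\LL_i\doteq\partial_t+\lambda_i(u(t,x))\,\partial_x-\partial_{xx}\,.
\]

\begin{definition}
A function on $\Sigma$ is \emph{regular} if it is bounded, continuous, and Lipschitz in $x$ uniformly in $t$.

A \emph{$j$-density} on $\Sigma$ is a bounded function $y\in C^{1,1}_{loc}\cap C([t_0,t_1];L^1)$, together with an equation
\[
y_t+(cy)_x-y_{xx}=g
\]
in which $c$ is locally Lipschitz, $|c-\lambda_j(0)|\leq\gamma$ and $g\in L^1(\Sigma)$. Its size is
\[
[y]\doteq\sup_{t_0\leq t\leq t_1}\norm{y(t)}_{L^1}+\norm{g}_{L^1(\Sigma)}\,.
\]
\end{definition}

By \eqref{eq:vj} and \eqref{eq:qv}, each $v_j$ is a $j$-density with $[v_j]\lesssim\delta$.

Differential inequalities for regular functions are meant in the sense of distributions. We will use the maximum principle in the form
\begin{equation}
\label{eq:mp}
\Xi\ \text{regular}\,,\quad\LL_i\Xi\leq0\ \text{on }\Sigma\qquad\Longrightarrow\qquad
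\sup_x\Xi(t_1,x)\leq\sup_x\Xi(t_0,x)\,.
\end{equation}
It follows from the classical one. Indeed, $\lambda_i(u)$ is Lipschitz on $\Sigma$ and $\Xi_x$ is bounded, so a mollification of $\Xi$ at scale $\nu$ is a bounded smooth subsolution up to an error that tends uniformly to zero with $\nu$.

\begin{lemma}
\label{L:trans}
Let $y$ be a $j$-density on $\Sigma$, and let $i\neq j$.
\begin{enumerate}
\item[(a)] For every $i$-density $y'$ one has $\iint_\Sigma|y|\,|y'|\,dx\,dt\leq\gamma^{-1}[y]\,[y']$.
\item[(b)] There is a regular function $\Phi_i[y]$ such that $\LL_i\Phi_i[y]\geq|y|$ and $|\Phi_i[y]|\leq\gamma^{-1}[y]$ on $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is~\cite[Lemma~7.1]{BB}. For part (b) we start from Kato's inequality
\[
|y|_t+(c|y|)_x-|y|_{xx}\leq|g|\,.
\]
Let $Y(t,x)$ be the integral of $|y(t,\cdot)|$ over $(-\infty,x)$ if $j>i$, and over $(x,\infty)$ if $j<i$. We integrate the inequality over the same half line; there is no contribution from infinity because $y\in L^1(\Sigma)$. In both cases the result is
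\[
\LL_iY\leq-|c-\lambda_i(u)|\,|y|+\norm{g(t)}_{L^1}\leq-\gamma|y|+\norm{g(t)}_{L^1}\,.
\]
The function $\Phi_i[y]\doteq\gamma^{-1}\big(\int_{t_0}^t\norm{g(t')}_{L^1}\,dt'-Y\big)$ has the required properties.
\end{proof}

\subsection{Two systems of coordinates}

The first coordinates, $w=W(u)$, turn the curves $R_j$ into the axes. They are defined near the origin by
\[
u=R_1(w_1)+\dots+R_N(w_N)\,.
\]
Set $\rho_l\doteq\sum_{j\neq l}|w_j|$. Since $|u-R_l(w_l)|\leq\rho_l$ and $W_j(R_l(s))=0$ for $j\neq l$, we have
\begin{equation}
\label{eq:W}
|\lambda_l(u)-\mu_l(w_l)|\lesssim\rho_l\,,\qquad
|DW_j(u)\,r_l(u)|\lesssim\rho_l\quad\text{for }j\neq l\,.
\end{equation}

The second coordinates, $z=Z(u)$, diagonalize $A$ at the points of $\MC$. They are defined by
\[
u=\sum_{j=1}^Nz_j\,r_j(0)\quad\text{under (M0)}\,,\qquad\qquad
u=R_k(z_k)+\sum_{j\neq k}z_j\,r_j(R_k(z_k))\quad\text{under (M1)}\,.
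\]
In both cases $DZ_i=l_i$ on $\MC$ for every $i$, so that
\begin{equation}
\label{eq:Z}
|DZ_i(u)\,r_j(u)|\lesssim d(u)\qquad\text{for }j\neq i\,.
\end{equation}
For $i\in I$, the functions $W_i$ and $Z_i$ vanish on $\MC$ and have the same differential at the origin. Therefore
\begin{equation}
\label{eq:wz}
|w_i|+|z_i|\lesssim d(u)\,,\qquad |w_i-z_i|\lesssim|u|\,d(u)\qquad\text{for }i\in I\,.
\end{equation}
Conversely, the two definitions give at once
\begin{equation}
\label{eq:dw}
d(u)\leq\sum_{i\in I}|w_i|\,,\qquad d(u)\leq\sum_{i\in I}|z_i|\,.
\end{equation}
Below, $w_j$ and $z_j$ stand for the coordinates of $u(t,x)$.

\section{Estimates on the viscous solution}
\label{S:estimates}

We prove here three estimates which hold with no assumption on the orders $p_i$. The first one is in $L^1$ and the other two are pointwise.

\subsection{A scalar balance law for each component}

Each $w_j$ solves a scalar viscous conservation law, up to a source whose integral over all times is controlled by $m$. A related comparison with scalar laws was used by Liu and Yang~\cite{LiuYang} to bound the $L^1$ norm of Glimm solutions.

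\begin{lemma}
\label{L:balance}
For $j=1,\dots,N$, on every strip $\Sigma$ one has
\begin{equation}
\label{eq:wj}
w_{j,t}+\mu_j(w_j)\,w_{j,x}-w_{j,xx}=g_j\,,\qquad \norm{g_j}_{L^1(\Sigma)}\lesssim\delta m\,.
\end{equation}
The function $w_j$ is a $j$-density with $[w_j]\lesssim m$, and
\begin{equation}
\label{eq:energy}
\iint_\Sigma w_{j,x}^2\,dx\,dt\lesssim m\,\sup_\Sigma|w_j|\,.
\end{equation}
\end{lemma}

\begin{proof}
\firststep
\step{Form of the source}
Applying $DW_j(u)$ to~\eqref{eq:par} and writing $u_x=\sum_lq_lr_l(u)$, we obtain the equation in~\eqref{eq:wj} with
\[
g_j=\sum_{l=1}^N\big(\mu_j(w_j)-\lambda_l(u)\big)\big(DW_j\,r_l\big)\,q_l-D^2W_j(u_x,u_x)\,.
\]
By~\eqref{eq:W} the coefficient of $q_l$ is $O(\rho_l)$, both for $l=j$ and for $l\neq j$. With~\eqref{eq:qv} this yields
\begin{equation}
\label{eq:gj}
|g_j|\lesssim\sum_{l\neq l'}|w_{l'}|\,|v_l|+\sum_lw_{l,x}^2\,.
\end{equation}
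In particular $|g_j|\lesssim|u_x|$, so that $G\doteq\sum_j\norm{g_j}_{L^1(\Sigma)}$ is finite. Moreover, $\mu_j(w_j)w_{j,x}=(c_jw_j)_x$ with $c_j=\int_0^1\mu_j(\theta w_j)\,d\theta=\lambda_j(0)+O(\delta)$. By Proposition~\ref{P:BB}(a), $w_j$ is thus a $j$-density with $[w_j]\lesssim m+G$.

\step{Closing the estimate}
For $l\neq l'$, Lemma~\ref{L:trans}(a) gives
\[
\iint_\Sigma|w_{l'}|\,|v_l|\lesssim\delta\,(m+G)\,.
\]
Next we multiply the equation for $w_l$ by $w_l$ and integrate. The convective term is an exact derivative, whence
\begin{equation}
\label{eq:energy0}
\iint_\Sigma w_{l,x}^2\leq\frac12\int_\R w_l^2(t_0,x)\,dx+\iint_\Sigma|w_l|\,|g_l|
\lesssim(m+G)\sup_\Sigma|w_l|\,.
\end{equation}
As $|w_l|\lesssim\delta$, \eqref{eq:gj} now implies $G\lesssim\delta(m+G)$. For $\delta$ small we conclude that $G\lesssim\delta m$. Then~\eqref{eq:energy0} becomes~\eqref{eq:energy}.
\end{proof}

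\subsection{The gradient is controlled by the amplitude}

Applying $DZ_i(u)$ to~\eqref{eq:par} we find
\[
\LL_iz_i=\sum_{j\neq i}\big(\lambda_i(u)-\lambda_j(u)\big)\big(DZ_i\,r_j\big)\,q_j-D^2Z_i(u_x,u_x)\,.
\]
Hence, by \eqref{eq:Z} and \eqref{eq:qv}, for $t\geq\hat t$ and $i=1,\dots,N$,
\begin{equation}
\label{eq:zi}
|\LL_iz_i|\lesssim d(u)\sum_{j\neq i}|v_j|+|u_x|^2\,.
\end{equation}
The next lemma will be used to handle the quadratic term. Under (M1) the contact wave may be much larger than $d(u)$, and we have to wait until the viscosity has flattened it.

\begin{lemma}
\label{L:grad}
Let $0<a\leq\delta$ and $T\geq\hat t$. If $d(u)\leq a$ for all $t\geq T$, then $|u_x|\lesssim a$ for all $t\geq T+a^{-2}$.
\end{lemma}

\begin{proof}
\firststep
\step{Improving a given bound}
Let $0<\beta\leq\delta$ and $\tau\doteq\delta/\beta^2\geq1$. Suppose that $t-\tau\geq T$ and that $|u_x|\leq\beta$ on $[t-\tau,t]\times\R$. We claim that
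\begin{equation}
\label{eq:improve}
\norm{u_x(t)}_{L^\infty}\leq C_0\,a+\beta/4
\end{equation}
for a constant $C_0\geq1$. Set $f_i\doteq z_{i,t}+\lambda_i(0)z_{i,x}-z_{i,xx}$. For $0<\tau'\leq\tau$, Duhamel's formula gives
\begin{equation}
\label{eq:duh}
\norm{z_{i,x}(t)}_{L^\infty}\lesssim\frac{\norm{z_i(t-\tau')}_{L^\infty}}{\sqrt{\tau'}}+\sqrt{\tau'}\sup_{[t-\tau',t]\times\R}|f_i|\,.
\end{equation}
We distinguish two cases.
\begin{itemize}
\item If $i\in I$, then $|z_i|\lesssim a$. Moreover $|f_i|\lesssim\delta\beta$, by~\eqref{eq:zi} and $|\lambda_i(u)-\lambda_i(0)|\lesssim\delta$. With $\tau'=1$ we get $|z_{i,x}(t)|\lesssim a+\delta\beta$.
\item Let $i=k$ be the index in (M1). As $\lambda_k$ is constant on $\MC$, we have $|\lambda_k(u)-\lambda_k(0)|\lesssim a$. Thus~\eqref{eq:zi} gives $|f_k|\lesssim(a+\beta)\beta$, while $|z_k|\lesssim\delta$. With $\tau'=\tau$ we get $|z_{k,x}(t)|\lesssim\sqrt\delta\,(a+\beta)$.
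\end{itemize}
Since $|u_x|\lesssim\sum_i|z_{i,x}|$, the claim follows for $\delta$ small.

\step{Iteration}
Let $\beta_l\doteq2^{-l}\delta$, and let $n$ be the first index with $\beta_n<4C_0a$. The bound $|u_x|\leq\beta_0$ holds for all $t\geq T$, which settles the case $n=0$. For $l<n$, the right-hand side of~\eqref{eq:improve} with $\beta=\beta_l$ is at most $\beta_{l+1}$. By induction, $|u_x|\leq\beta_n<4C_0a$ for $t\geq T+\sum_{l<n}\delta\beta_l^{-2}$. If $n\geq1$ then $\beta_n\geq2a$, so this sum is at most $\delta\beta_n^{-2}\leq a^{-2}$.
\end{proof}

\subsection{The amplitude along characteristics}

We now show that $w_i$ and $-w_i$ are subsolutions for $\LL_i$, up to corrections that are small compared with the amplitude.

\begin{lemma}
\label{L:sub}
In the setting of Lemma~\ref{L:grad}, let $\Sigma$ be a strip with $t_0\geq T+a^{-2}$. For every $i\in I$ and $\kappa\in\{-1,1\}$ there is a regular function $\zeta$ on $\Sigma$ such that
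\[
\LL_i\zeta\leq0\,,\qquad |\zeta-\kappa w_i|\lesssim\delta a\,.
\]
\end{lemma}

\begin{proof}
We have $z_{i,x}=\sum_j(DZ_i\,\tilde r_j)\,v_j$ with $DZ_i\,\tilde r_i\geq1/2$. Therefore $|u_x|\lesssim|z_{i,x}|+\sum_{j\neq i}|v_j|$. On $\Sigma$ we also have $|v_j|\lesssim a$, by Lemma~\ref{L:grad} and~\eqref{eq:qv}. Inserting both facts in~\eqref{eq:zi}, we find a constant $C_1>0$ such that
\[
|\LL_iz_i|\leq C_1\,z_{i,x}^2+C_1\,a\sum_{j\neq i}|v_j|\,.
\]
The first term is removed by the usual exponential substitution. If $E(s)\doteq(e^{C_1s}-1)/C_1$ and $\delta$ is small, then
\[
\LL_iE(\kappa z_i)=E'(\kappa z_i)\big(\kappa\,\LL_iz_i-C_1z_{i,x}^2\big)\leq2C_1\,a\sum_{j\neq i}|v_j|\,.
\]
By Lemma~\ref{L:trans}(b), the regular function
\[
\zeta\doteq E(\kappa z_i)-2C_1\,a\sum_{j\neq i}\Phi_i[v_j]
\]
satisfies $\LL_i\zeta\leq0$, and $|\Phi_i[v_j]|\lesssim\delta$. Finally, \eqref{eq:wz} gives $|E(\kappa z_i)-\kappa w_i|\lesssim z_i^2+|z_i-w_i|\lesssim\delta a$.
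\end{proof}

\section{Decay and stability of the solution}
\label{S:proofs}

The theorems of the Introduction are proved in the following order.
\begin{itemize}
\item[\S~\ref{Ss:potential}] Builds a potential that grows along the $i$-th characteristics wherever $w_i$ is large.
\item[\S~\ref{Ss:halving}] Bounds the time needed to halve the amplitude.
\item[\S~\ref{Ss:upper}] Proves Theorem~\ref{Th:decay} and the upper bounds in Theorem~\ref{Th:sharp}.
\item[\S~\ref{Ss:lower}] Proves the lower bounds in Theorem~\ref{Th:sharp}.
\item[\S~\ref{Ss:stab}] Proves Theorem~\ref{Th:stab}.
\end{itemize}
In \S\S~\ref{Ss:potential}--\ref{Ss:upper} we assume that no $\mu_i$, $i\in I$, is constant on a nontrivial interval with endpoint $0$. This is certainly true if $p<\infty$.

\subsection{A potential that detects the nonlinearity}
\label{Ss:potential}

Fix once and for all a smooth function $\chi$ which is positive on $(0,1)$ and vanishes elsewhere. Given $i\in I$, $\kappa\in\{-1,1\}$ and $0<b\leq\delta$, define
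\[
\eta(s)\doteq\kappa\,\mu_i'(s)\,\chi(\kappa s/b)\,,\qquad
H(s)\doteq\int_0^s\mu_i'(s')\,\eta(s')\,ds'\,,\qquad
h\doteq H(\kappa b)\,,\qquad B\doteq\norm{\eta''}_{L^\infty}\,.
\]
Our assumption on $\mu_i$ ensures that $h,B>0$. Whatever the sign of $\mu_i'$, one has
\begin{equation}
\label{eq:H}
H(s)\geq0\quad\text{for all }s\,,\qquad H(s)=h\quad\text{if }\kappa s\geq b\,.
\end{equation}
Since $\eta$ is supported between $0$ and $\kappa b$,
\begin{equation}
\label{eq:eta}
|\eta'(s)|\leq bB\,,\qquad |\eta(s)|\leq bB\min\{|s|,b\}\,.
\end{equation}

\begin{definition}
The \emph{nonlinearity of the system at amplitude $b$} is
\[
\Lambda(b)\doteq\min_{i\in I,\ \kappa=\pm1}\ \frac{h}{bB}>0\,.
\]
\end{definition}

If $p_i<\infty$, then $|\mu_i'(s)|$ is comparable to $|s|^{p_i-1}$ near $0$, and the $l$-th derivative of $\mu_i$ is $O(b^{p_i-l})$ on $[-b,b]$ for $l=1,2,3$. Thus $h\gtrsim b^{2p_i-1}$ and $B\lesssim b^{p_i-3}$. It follows that
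\begin{equation}
\label{eq:Lambda}
\Lambda(b)\gtrsim b^{p+1}\qquad\text{if }p<\infty\,.
\end{equation}

\begin{lemma}
\label{L:potential}
Let $0<b\leq a\leq\delta$, and suppose that $d(u)\leq a$ on the strip $\Sigma$. For $i\in I$ and $\kappa\in\{-1,1\}$ there is a regular function $\Pi$ on $\Sigma$ such that
\[
\LL_i\Pi\geq H(w_i)\,,\qquad |\Pi|\lesssim aBm\,.
\]
\end{lemma}

\begin{proof}
\firststep
\step{The primitive}
Let $Q(s)\doteq\int_0^s\mu_i\,\eta'$. An integration by parts shows that $\mu_i\eta-Q=H$. By~\eqref{eq:wj},
\[
\eta(w_i)_t+Q(w_i)_x-\eta(w_i)_{xx}=f\doteq\eta'(w_i)\,g_i-\eta''(w_i)\,w_{i,x}^2\,.
\]
Hence the regular function $\Pi_0(t,x)\doteq\int_{-\infty}^x\eta(w_i(t,x'))\,dx'$ satisfies
\begin{equation}
\label{eq:Pi0}
\LL_i\Pi_0=H(w_i)+\big(\lambda_i(u)-\mu_i(w_i)\big)\,\eta(w_i)+\int_{-\infty}^xf(t,x')\,dx'\,.
\end{equation}
By~\eqref{eq:eta} we have $|\Pi_0|\leq bB\norm{w_i(t)}_{L^1}\lesssim bBm$.

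\step{The two error terms}
Since $|w_i|\lesssim a$ on $\Sigma$, Lemma~\ref{L:balance} and~\eqref{eq:eta} give
\[
\norm{f}_{L^1(\Sigma)}\lesssim bB\,\delta m+B\,am\lesssim aBm\,.
\]
By \eqref{eq:W} and \eqref{eq:eta}, the middle term in~\eqref{eq:Pi0} is at most $C_2\,b^2B\sum_{j\neq i}|w_j|$ in absolute value. We therefore set
\[
\Pi\doteq\Pi_0+C_2\,b^2B\sum_{j\neq i}\Phi_i[w_j]+\int_{t_0}^t\norm{f(t')}_{L^1}\,dt'\,.
\]
Lemma~\ref{L:trans}(b) yields $\LL_i\Pi\geq H(w_i)$. It also yields $|\Phi_i[w_j]|\lesssim[w_j]\lesssim m$, and the bound on $\Pi$ follows.
\end{proof}

\subsection{Halving the amplitude}
\label{Ss:halving}

\begin{proposition}
\label{P:halving}
There is a constant $C_*$ such that, for $\delta$ small, the following holds. Let $0<a\leq\delta$ and $T\geq\hat t$, and suppose that $d(u)\leq a$ for all $t\geq T$. Then
\[
d(u)\leq\frac a2\qquad\text{for all }\ t\geq T+\frac1{a^2}+\frac{C_*\,m}{\Lambda\big(a/(8N)\big)}\,.
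\]
\end{proposition}

\begin{proof}
We may assume $m>0$. Set $b\doteq a/(8N)$ and $t_0\doteq T+a^{-2}$, and take any $t_1>t_0$. Fix $i\in I$ and $\kappa\in\{-1,1\}$. Let $\zeta$ and $\Pi$ be the functions given on $[t_0,t_1]\times\R$ by Lemmas~\ref{L:sub} and~\ref{L:potential}. If $\delta$ is small, independently of $a$, then
\begin{equation}
\label{eq:zetaw}
|\zeta-\kappa w_i|\leq b\,.
\end{equation}
By~\eqref{eq:wz} we have $|w_i|\leq C_3a$. Thus $\zeta-2b\leq\kappa w_i-b$ is at most $C_3a$ everywhere, and it is nonpositive where $\kappa w_i<b$. In view of~\eqref{eq:H}, this means that
\[
\zeta-2b\leq\frac{C_3a}{h}\,H(w_i)\,.
\]
Consequently the regular function
\[
\Xi\doteq(t-t_0)(\zeta-2b)-\frac{C_3a}{h}\,\Pi
\]
satisfies
\[
\LL_i\Xi=(\zeta-2b)+(t-t_0)\,\LL_i\zeta-\frac{C_3a}{h}\,\LL_i\Pi\leq0\,.
\]
The maximum principle~\eqref{eq:mp} gives, for every $x$,
\[
(t_1-t_0)\big(\zeta(t_1,x)-2b\big)\leq\frac{2C_3a}{h}\sup|\Pi|\,.
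\]
The right-hand side is $O(a^2Bm/h)$. Since $a=8Nb$ and $bB/h\leq1/\Lambda(b)$, it is at most $C_*\,b\,m/\Lambda(b)$ for a suitable constant $C_*$. If $t_1-t_0\geq C_*m/\Lambda(b)$, we obtain $\zeta(t_1,x)\leq3b$, and then $\kappa w_i(t_1,x)\leq4b$ by~\eqref{eq:zetaw}. This holds for all $i\in I$ and for both signs. By~\eqref{eq:dw}, $d(u(t_1,x))\leq4Nb=a/2$.
\end{proof}

\subsection{Proof of the upper bounds}
\label{Ss:upper}

Fix $\delta$ so that all the previous statements hold, and let $\overline\delta\leq\delta/K$. Given $\ou\in\Dom(\overline\delta)$ and $\eps>0$, let $u$ solve~\eqref{eq:par} with $u(0,x)=\ou(\eps x)$. Then $S^\eps_t\ou(x)=u(t/\eps,x/\eps)$ and $m=\norm{\ou}_{L^1}/\eps$.

Set $a_n\doteq2^{-n}\delta$. We start from $d(u)\leq|u|\leq a_0$ and apply Proposition~\ref{P:halving} $n$ times. Back in the original variables, we find
\begin{equation}
\label{eq:iter}
\norm{d(S^\eps_t\ou)}_{L^\infty}\leq a_n\qquad\text{whenever}\qquad t\geq\eps\,T_n+K_n\norm{\ou}_{L^1}\,,
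\end{equation}
where
\[
T_n\doteq\hat t+\sum_{l<n}\frac1{a_l^2}\,,\qquad
K_n\doteq\sum_{l<n}\frac{C_*}{\Lambda\big(a_l/(8N)\big)}<\infty\,.
\]
These numbers depend neither on $\eps$ nor on $\ou$. Letting $\eps\to0$, we deduce that $\Omega(r)\leq a_n$ as soon as $rK_n<1$. This proves the ``if'' part of the first claim of Theorem~\ref{Th:sharp}.

Suppose now that $p<\infty$. By~\eqref{eq:Lambda} and $\hat t\lesssim\delta^{-2}$, there is $C_4$ such that $T_n\leq C_4a_n^{-2}$ and $K_n\leq C_4a_n^{-(p+1)}$. Given $t>0$, put
\[
\alpha\doteq\max\Big\{\big(2C_4\norm{\ou}_{L^1}/t\big)^{1/(p+1)},\ \big(2C_4\,\eps/t\big)^{1/2}\Big\}\,.
\]
If $\alpha\geq\delta$, then trivially $d(S^\eps_t\ou)\leq\alpha$. Otherwise choose $n$ with $\alpha\leq a_n<2\alpha$. The condition on $t$ in~\eqref{eq:iter} is then satisfied, and $d(S^\eps_t\ou)\leq2\alpha$. This is~\eqref{eq:decay} for $\eps>0$. The case $\eps=0$ follows by convergence in $L^1_{loc}$. Theorem~\ref{Th:decay} is proved, and with it the upper bound in the second claim of Theorem~\ref{Th:sharp}.\qed

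\subsection{Proof of the lower bounds}
\label{Ss:lower}

\firststep
\step{Smooth simple waves}
Fix a smooth function $\varphi\geq0$, supported in $[-1,1]$, with maximum $1$ and total variation $2$. Let $i\in I$, $\kappa=\pm1$, $0<a\leq\overline\delta/2$ and $t>0$. Set $M(a)\doteq\max_{0\leq s\leq a}|\mu_i'(\kappa s)|$, and choose $\ell>0$ with
\begin{equation}
\label{eq:ell}
\ell\geq2\,t\,a\,M(a)\,\norm{\varphi'}_{L^\infty}\,.
\end{equation}
By the method of characteristics, the scalar equation $s_\tau+\mu_i(s)s_x=0$ with datum $\kappa a\,\varphi(x/\ell)$ has a smooth, compactly supported solution for $0\leq\tau\leq t$, and $s(t,\cdot)$ attains the value $\kappa a$. The function $\tilde u\doteq R_i(s)$ is a smooth solution of~\eqref{eq:sys}. Its datum $\ou$ belongs to $\Dom(\overline\delta)$, and $\norm{\ou}_{L^1}\leq2a\ell$.

The standard error formula for Lipschitz flows~\cite[Theorem~2.9]{BressanBook} gives
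\[
\norm{S^\eps_t\ou-\tilde u(t)}_{L^1}\leq L\,\eps\int_0^t\norm{\tilde u_{xx}(\tau)}_{L^1}\,d\tau\,,
\]
so that $S_t\ou=\tilde u(t)$. As $W_i(R_i(s))=s$, \eqref{eq:wz} implies $\norm{d(S_t\ou)}_{L^\infty}\gtrsim a$. We conclude that
\begin{equation}
\label{eq:lower}
\Omega(2a\ell/t)\gtrsim a\qquad\text{whenever \eqref{eq:ell} holds.}
\end{equation}

\step{Conclusion}
If $\mu_i$ is constant between $0$ and $\kappa a$ for some $a>0$, then $M(a)=0$ and every $\ell>0$ is allowed. By~\eqref{eq:lower}, $\Omega(r)$ does not tend to zero. This completes the first claim of Theorem~\ref{Th:sharp}.

Next, let $q$ be an integer with $1\leq q\leq p$, and pick $i\in I$ with $p_i\geq q$. Then $M(a)\leq C_qa^{q-1}$, and we may take $\ell=2C_q\norm{\varphi'}_{L^\infty}\,t\,a^q$. Now~\eqref{eq:lower} gives $\Omega(r)\geq c_q\,r^{1/(q+1)}$ for all small $r$, with $c_q>0$. If $p<\infty$, the choice $q=p$ completes the second claim. If $p=\infty$, then $q$ is arbitrary and the third claim follows.\qed

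\subsection{Proof of the sup-norm stability}
\label{Ss:stab}

No assumption on the orders $p_i$ is made here; we only use \S\S~\ref{S:viscous}--\ref{S:estimates}.

\firststep
\step{An estimate for the viscous solution}
Let $u$ solve~\eqref{eq:par}. Fix $0<\alpha\leq\delta$ and set
\[
t_0\doteq\hat t+\alpha^{-2}\,,\qquad a\doteq\max\Big\{\alpha\,,\ \sup_{t\geq0}\norm{d(u(t))}_{L^\infty}\Big\}\leq\delta\,.
\]
Lemma~\ref{L:sub} applies, with $T=\hat t$, on $[t_0,t_1]\times\R$ for every $t_1>t_0$. By~\eqref{eq:mp},
\[
\norm{w_i(t_1)}_{L^\infty}\leq\norm{w_i(t_0)}_{L^\infty}+O(\delta a)\qquad\text{for }i\in I\,.
\]
Using \eqref{eq:wz} and \eqref{eq:dw}, and absorbing the term $O(\delta a)$ for $\delta$ small, we get
\begin{equation}
\label{eq:stab}
\sup_{t\geq0}\norm{d(u(t))}_{L^\infty}\lesssim\alpha+\sup_{0\leq t\leq t_0}\norm{d(u(t))}_{L^\infty}\,.
\end{equation}

\step{Lipschitz data}
Let $\ou\in\Dom(\delta/K)$ be Lipschitz continuous, and take $u(0,x)=\ou(\eps x)$. With $\Gamma$ denoting the heat kernel,
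\[
u(t)=\Gamma(t)*u(0)-\int_0^t\Gamma(t-\tau)*\big(A(u)u_x\big)(\tau)\,d\tau\,.
\]
We differentiate in $x$ and apply Gronwall's lemma with kernel $(t-\tau)^{-1/2}$. This gives $|u_x|\leq C(t_0)\,\eps\,\mathrm{Lip}(\ou)$ for $t\leq t_0$. The same formula then shows that $u(t)-u(0)\to0$ uniformly on $[0,t_0]\times\R$ as $\eps\to0$. Letting first $\eps\to0$ and then $\alpha\to0$ in~\eqref{eq:stab}, we obtain $\norm{d(S_t\ou)}_{L^\infty}\lesssim\norm{d(\ou)}_{L^\infty}$ for all $t\geq0$.

\step{General data}
Given $\ou\in\Dom(\overline\delta)$, mollify $Z(\ou)$ and map the result back by $Z^{-1}$. This produces Lipschitz data $\ou_n\to\ou$ in $L^1$, with $\TV\ou_n\lesssim\overline\delta$. By \eqref{eq:wz} and \eqref{eq:dw}, they satisfy $\norm{d(\ou_n)}_{L^\infty}\lesssim\norm{d(\ou)}_{L^\infty}$. If $\overline\delta$ is small enough, Step~2 applies to each $\ou_n$. Since $S_t$ is continuous in $L^1$, Theorem~\ref{Th:stab} follows.\qed

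\section{List of symbols}

\noindent
$S^\eps_t$, $S_t$: Flow of the viscous system~\eqref{eq:visc}, and its limit as $\eps\to0+$.
\\[.3\baselineskip]
$R_i$, $\mu_i$, $p_i$: Integral curve of $r_i$ through the origin, speed along it, and order of the $i$-th field.
\\[.3\baselineskip]
$\MC$, $I$, $d$, $p$: Set and indices chosen in (M0) or (M1), distance from $\MC$, and largest $p_i$ with $i\in I$.
\\[.3\baselineskip]
$\overline\delta$, $\delta$: Bounds on the total variation of the datum and of the viscous solution.
\\[.3\baselineskip]
$m$, $\hat t$: The $L^1$ norm of the datum for~\eqref{eq:par}, and the waiting time of Proposition~\ref{P:BB}.
\\[.3\baselineskip]
$v_j$, $q_j$: Components of $u_x$ along $\tilde r_j$ and along $r_j(u)$.
\\[.3\baselineskip]
$w_j$, $z_j$: Coordinates adapted to the curves $R_j$ and to the set $\MC$.
\\[.3\baselineskip]
$\LL_i$, $\Phi_i[y]$: Scalar operator with drift $\lambda_i(u)$, and transversal potential of Lemma~\ref{L:trans}.
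\\[.3\baselineskip]
$\Omega$, $\Lambda$: Decay function, see \S~\ref{Ss:statements}, and nonlinearity at a given amplitude, see \S~\ref{Ss:potential}.

\end{document}
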